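\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\HH{\mathbb H}\def\H{\mathcal H}\def\M{\mathcal M}\def\O{\mathcal O}
\def\A{\mathcal A}\def\S{\mathcal S}\def\U{\mathcal U}\def\V{\mathcal V}
\def\W{\mathcal W}\def\Y{\mathcal Y}\def\ZZ{\mathcal Z}\def\L{\mathcal L}
\def\o{\mathfrak o}\def\p{\mathfrak p}\def\n{\mathfrak n}
\def\l{\lambda}\def\e{\varepsilon}\def\f{\varphi}
\DeclareMathOperator{\Gl}{Gl}\DeclareMathOperator{\Sl}{Sl}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
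\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Exp}{Exp}\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\rk}{rk}
\def\Nil{\mathrm{Nil}}\def\Bun{\mathrm{Bun}}\def\ori{\mathrm{or}}
\def\sHom{\mathcal Hom}\def\sEnd{\mathcal End}

\title{On the Poincar\'e polynomials of the Character Varieties\\ of non-orientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the rational Betti numbers of the twisted $\Gl_n$-character varieties of closed non-orientable surfaces, for every odd $n$. The answer is a sum over partitions. It has half of the hook factors of the formula for orientable surfaces, and the parity of the arm decides which half.

These varieties are diffeomorphic to real loci of moduli spaces of Higgs bundles, so counting points does not give their Betti numbers. We prove instead that two stratifications of the real nilpotent cone are perfect, one by a Morse--Bott argument and the other with a hyperelliptic involution.

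The case $n=3$ is worked out, and a formula for the mixed Hodge polynomial is conjectured.
\end{abstract}

\section{Introduction}

This paper gives a formula for the Betti numbers of the twisted character varieties of closed non-orientable surfaces. Fix $r\ge2$, put $g=r-1$, and let $n$ be odd. Write $\theta(A)={}^TA^{-1}$ and let $\zeta_n$ be a primitive $n$th root of unity. The varieties in question are
\begin{equation}\label{e:M}
\M_n:=\{A_1,\dots,A_r\in\Gl_n(\C)\mid A_1\theta(A_1)\cdots A_r\theta(A_r)=\zeta_nI_n\}/\!/\Gl_n(\C),
\end{equation}
where $\gamma$ acts by $A_i\mapsto\gamma A_i\,{}^T\gamma$. They are attached to the connected sum of $r$ projective planes, whose orientation cover has genus $g$. The variety $\M_n$ is smooth and affine, of dimension $\delta:=n^2(g-1)+1$.

For orientable surfaces, the Frobenius formula gave the $E$-polynomials of the twisted character varieties of $\Gl_n$ \cite{HRV} and of $\Sl_n$ \cite{Mer}. An $E$-polynomial is an alternating sum, and the real object of interest was the cohomology behind it. Hausel and Rodriguez-Villegas conjectured the Betti numbers for $\Gl_n$. Schiffmann \cite{Sch} computed them, and Mellit \cite{Mel} showed that the result is the conjectured one.

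For non-orientable surfaces only the first step has been taken. Letellier and Rodriguez-Villegas \cite{LRV} found the $E$-polynomial of $\M_n$, and Baird and Wong \cite{BW} treated surfaces with boundary. For even $r$, the $E$-polynomial of $\M_n$ is essentially that of an orientable surface. Scognamiglio \cite{Sco} showed that $\M_n\cong\C^\times$ when $r=2$, which refutes the formula for the cohomology that this coincidence suggests. To our knowledge, the Betti numbers of $\M_n$ were not known, or conjectured correctly, for any $n\geq3$ and $r\ge3$.

The difficulty is that $\M_n$ is diffeomorphic to a \emph{real locus} of a moduli space of Higgs bundles. Baird \cite{Ba2} has obtained $\Z/2$-Betti numbers of real Higgs moduli spaces from Mellit's formula by a motivic argument. There is no such route over $\Q$, because the rational Poincar\'e polynomial is not additive on real varieties. For instance, blowing up a point of $S^2$ gives $\R P^2$, while $(1+t^2)-1\ne1-(1+t)$.

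Our strategy is to work on the stack of nilpotent Higgs bundles, and to prove that every long exact sequence we use splits. For the Harder--Narasimhan stratification, the usual argument with Euler classes \cite{AB} is not available, since $B\R^\times$ has the rational cohomology of a point. We replace it with a Thom class built from a moment map (Proposition \ref{p:split}). This is the main new step. For the stratification by Jordan type, which we take from \cite{Sch,MS}, the splitting comes from a parity argument.

For a partition $\l$, whose boxes have arms $a$ and legs $l$, put
\begin{equation}\label{e:hook}
\H_\l(z,w):=\frac{\prod_{\square\in\l}(w^{2l+1}-z^{2a+1})^g}
{\prod_{a\text{ even}}(w^{2l+1}-z^{2a}w^{-1})\ \prod_{a\text{ odd}}(w^{2l+1}-z^{2a+2}w)} .
\end{equation}
With $\Log$ the plethystic logarithm and $[y^n]$ the coefficient of $y^n$, define
\begin{equation}\label{e:Hn}
\Omega:=\sum_\l\H_\l(z,w)\,y^{|\l|},\qquad \HH_n(z,w):=(w-w^{-1})\,[y^n]\Log\Omega .
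\end{equation}

\begin{thm}\label{t:main}
Let $n$ be odd and $r\ge2$. The rational function $\HH_n(z,w)$ has no pole along $w=1$, and
\[
\sum_i\dim H^i(\M_n,\Q)\,t^i=t^{\delta}\,\HH_n(-t^{-1},1).
\]
\end{thm}

\begin{rem}
By Proposition \ref{p:nah}, this is also the Poincar\'e polynomial of the space of stable real Higgs bundles of rank $n$ and degree prime to $n$, on any real curve of genus $g$ without real points.
\end{rem}

The first case beyond rank one reads as follows.

\begin{cor}\label{c:three}
For $n=3$, the polynomial $\HH_3(-t,1)/(1+t)^g$ equals
\begin{multline*}
\frac{(1+t^3)^g\big((1+t^5)^g-(1+t)^g\big)}{(1-t^4)^2}+\frac{g(1+t)^g(1+t^3)^{g-1}}{1-t^4}\\
+\frac{g(3g-1)}6(1+t)^{2g-2}-\frac g3(1+t)^{2g-1}+\frac{(1+t)^{2g}-(1-t+t^2)^g}9 .
\end{multline*}
\end{cor}

We expect the variable $w$ to record the weights.

\begin{conj}\label{c:conj}
For odd $n$,
\[
\sum_{i,j}\dim\operatorname{gr}^W_{j}H^i_c(\M_n,\Q)\,q^{j/2}t^i=(t\sqrt q)^\delta\,\HH_n(-t\sqrt q,1/\sqrt q).
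\]
\end{conj}

\begin{rem}
Theorem \ref{t:main} is the case $q=1$ of this identity. When $zw=1$, the function \eqref{e:hook} becomes $\prod(w^{2l+1}-z^{2a+1})^{r-2}$, so the case $t=-1$ is the theorem of \cite{LRV}. We do not prove the two-variable statement. Nor do we treat fixed determinant or non-central monodromy.
\end{rem}

The paper runs as follows. Section \ref{s:prelim} collects the combinatorial and topological tools. Section \ref{s:cone} passes from $\M_n$ to the real nilpotent cone. Section \ref{s:three} evaluates the formula for $n=3$. Section \ref{s:poly} proves Theorem \ref{t:main} by a chain of reductions, assuming two propositions and two lemmas. The propositions are proved in Section \ref{s:work} and the lemmas in the Appendix.

\section{Preliminaries}\label{s:prelim}

\subsection{Combinatorics}

Let $\l=(\l_1\ge\l_2\ge\cdots)$ be a partition with conjugate $\l'$. The box in row $i$ and column $j$ has arm $a=\l_i-j$ and leg $l=\l'_j-i$. We write $\ell_m$ for the number of rows of length $m$, and $m_s=\l_s-\l_{s+1}$ for the number of columns of height $s$. Put
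\begin{equation}\label{e:nu}
\nu(\l):=\sum_i(i-1)\l_i=\sum_{\square}l=\sum_m m\binom{\ell_m}2+\sum_{m<m'}m\,\ell_m\ell_{m'} .
\end{equation}

Let $\psi_j$ raise every variable to its $j$th power. Then $\Exp f=\exp\sum_j\psi_jf/j$, and its inverse is $\Log F=\sum_j\mu(j)\,\psi_j(\log F)/j$. With $(T;T)_\ell=\prod_{i=1}^\ell(1-T^i)$ we have $\sum_\ell x^\ell/(T;T)_\ell=\Exp\big(x/(1-T)\big)$.

A series $F\in\Z((T))[[x_1,\dots,x_M]]$ with constant term $1$ is \emph{admissible} if
$(1-T)\Log F\in\Z[T^{\pm1}][[x_1,\dots,x_M]]$.

\begin{thm}[Kontsevich--Soibelman {\cite[Theorem 9]{KS}}]\label{t:KS}
If $\sum_\gamma a_\gamma x^\gamma$ is admissible and the $b_{ij}$ are integers, then
\[
\sum_\gamma a_\gamma x^\gamma\prod_i(-1)^{b_{ii}\gamma_i}T^{b_{ii}\binom{\gamma_i}2}\prod_{i<j}T^{b_{ij}\gamma_i\gamma_j}
\]
is admissible.
\end{thm}

This is the statement of \cite{KS} after rescaling the $x_i$ by powers of $T^{1/2}$.

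\subsection{Topology of real stacks}

Our stacks are defined over $\R$, and those of finite type are quotient stacks. We write $H^*(\Y,\L)$ for the cohomology and $H_*(\Y,\L)$ for the \emph{Borel--Moore} homology of the real locus of $\Y$. Both are defined equivariantly \cite{BL}. The coefficients are rational local systems of rank one with trivial square, and $P(\Y,\L)$ is the Poincar\'e series of $H^*(\Y,\L)$. We use four standard facts.

\begin{itemize}
\item[(a)] A closed substack and its complement give a long exact sequence in homology.
\item[(b)] If $\Y$ is smooth of dimension $e$, then $H_{e-i}(\Y,\L)=H^i(\Y,\L\otimes\ori_\Y)$.
\item[(c)] Call $f\colon\Y\to\ZZ$ an \emph{affine fibration} if it is an iterated torsor under vector bundle stacks. Then $f^*$ is an isomorphism in cohomology. It is also an isomorphism $H_j(\ZZ,\L)\to H_{j+e}(\Y,f^*\L\otimes\ori_f)$, where $e$ is the relative dimension.
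\item[(d)] Removing a closed substack of codimension at least $e$ from a smooth stack does not change $H^i$ for $i\le e-2$.
\end{itemize}

We use (b) and (d) to define the homology of the smooth stacks of infinite type that occur below. A family of two-term complexes $\mathcal C$ of vector bundles on a curve with $\HH^2(\mathcal C)=0$ defines a vector bundle stack $R\Gamma(\mathcal C)[1]$ of rank $-\chi(\mathcal C)$. The vanishing holds whenever the differential is generically surjective.

\subsection{The curve}\label{s:curve}

Let $X$ be the smooth projective real curve $\eta^2=-\prod_{j=1}^{g+1}(\xi^2+j^2)$. It has genus $g\geq1$ and no real points. Let $K$ be its canonical bundle, let $C=X(\C)$, and let $N$ be the quotient of $C$ by conjugation. Then $N$ is the connected sum of $r$ projective planes.

All closed points of $X$ have degree $2$, so we put $d(E):=\frac12\deg E$. Thus $d(K)=g-1$. The \emph{slope} of $E$ will mean $d(E)/\rk E$.

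Let $\ori$ be the orientation system of $N$. The spaces $H^*(N,\Q)$ and $H^*(N,\ori)$ are the two eigenspaces of conjugation on $H^*(C)$. Their Poincar\'e polynomials are $1+gt$ and $gt+t^2$. The involution $\iota\colon\eta\mapsto-\eta$ of $X$ acts on $H^i(C)$ by $(-1)^i$.

\begin{defn}
A graded vector space with an action of $\iota$ is \emph{$\iota$-pure} if $\iota$ acts by $(-1)^i$ in degree $i$.
\end{defn}

Let $\e$ be the local system on $\Sym^eN$ given by the symmetric power of $\ori$. Then $H^*(\Sym^eN,\e^a)$ is the graded symmetric power $\Sym^eH^*(N,\ori^a)$. So it is $\iota$-pure, and
\begin{equation}\label{e:Z}
\sum_{e\ge0}t^{2ae}P(\Sym^eN,\e^a)\,x^e=Z_a(x):=\frac{(1+t^{2a+1}x)^g}{1-t^{4\lceil a/2\rceil}x}.
\end{equation}

\begin{rem}\label{r:orient}
To orient $N$ at a closed point is to identify the residue field with $\C$. This orients every module of finite length supported there. Now let $R$ be a family of torsion sheaves of length $e$, and $B$ a family of bundles of rank $m$. It follows that the real vector bundles $\Hom(B,R)$ and $\Ext^1(R,B)$, of rank $2me$, have orientation system $\e^m$, pulled back by the support of $R$. The identification commutes with $\iota$.
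\end{rem}

Let $\Bun_{m,d}$ be the stack of bundles $E$ on $X$ with $\rk E=m$ and $d(E)=d$. The next lemma is known (see \cite{Ba1}). We recall the proof because we need the action of $\iota$.

\begin{lem}\label{l:bun}
The real locus of $\Bun_{m,d}$ is connected, and the determinant induces an isomorphism on its fundamental group. Its cohomology is $\iota$-pure, with Poincar\'e series
\[
\beta_m:=(1+t)^g\prod_{a=1}^{m-1}Z_a(1).
\]
\end{lem}

\begin{proof}
By \cite{BHH,LS}, the real locus has the homotopy type of one component of the space of sections of $C\times_{\Z/2}BU(m)\to N$. Here $\Z/2$ acts on $BU(m)$ by conjugation. Since $BSU(m)$ is $3$-connected, the determinant is an isomorphism on $\pi_1$.

The Chern classes $c_k$, which take values in $\ori^k$, give a fibrewise rational equivalence from $BU(m)$ to $\prod_{k\le m}K(\ori^k,2k)$. Components of section spaces are nilpotent, and forming them commutes with rationalization \cite{Mol}. So the cohomology is free on the slant products $c_k/\gamma$ of positive degree, where $\gamma$ runs over a basis of the homology of $N$ with coefficients in $\ori^k$. For $\gamma$ of degree $j$, this generator has degree $2k-j$, and $\iota$ acts on it by $(-1)^j$. The generators from $c_1$ contribute $(1+t)^g$, and those from $c_{a+1}$ contribute $Z_a(1)$.
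\end{proof}

We put $\beta_0=1$.

\section{The Poincar\'e polynomial of a Character Variety}\label{s:cone}

\subsection{The nilpotent cone}

A Higgs bundle on $X$ is a bundle $E$ with a map $\f\colon E\to E\otimes K$. Semistability is tested over $\C$. The Harder--Narasimhan filtration is defined over $\R$ because it is unique.

Let $\Nil_{k,d}$ be the stack of Higgs bundles with $\rk E=k$, $d(E)=d$ and $\f$ nilpotent. It has dimension $D_k:=k^2(g-1)$. Let $\Nil^{ss}_{k,d}$ be its semistable part. Let $\o$ be the orientation system of the real line bundle $\det R\Gamma(X,\sEnd E)$.

\begin{defn}
For $\Y\subset\Nil_{k,d}$ locally closed, put
\[
H^{[i]}(\Y):=H_{D_k-i}(\Y,\o),\qquad h(\Y):=\sum_i\dim H^{[i]}(\Y)\,t^i .
\]
\end{defn}

The connecting maps in fact (a) raise $i$ by one. Tensoring with a line bundle shows that $h(\Nil^{ss}_{k,d})$ depends only on $k$ and on $d$ modulo $k$.

\subsection{From the Character Variety to the cone}

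\begin{prop}\label{p:nah}
There is an integer $d$ prime to $n$ such that $\M_n$ is homeomorphic to the space $M$ of stable Higgs bundles on $X$ with $\rk E=n$ and $d(E)=d$. Moreover
\[
\sum_i\dim H^i(\M_n,\Q)\,t^{\delta-i}=h(\Nil^{ss}_{n,d}).
\]
\end{prop}

\begin{proof}
The homeomorphism is the real form of non-abelian Hodge theory \cite{BGH}. It is stated for \eqref{e:M} in \cite[\S3.1]{Sco}, for any real curve without real points. (The sign in the reality condition on $\f$ there is removed by $\f\mapsto i\f$.) Since $n$ is odd, it is prime to the degree $2d$, so semistable Higgs bundles are stable.

The Hitchin map is proper on $M$, and scaling $\f$ by positive numbers contracts its base. So $M$ has the cohomology of its compact subset $M_0$ of nilpotent Higgs bundles. The real locus of $\Nil^{ss}_{n,d}$ maps to $M_0$ with fibre $B\R^\times$. This fibre is rationally acyclic, orientable and of dimension $-1$. Hence $H_{j}(\Nil^{ss}_{n,d},\Q)=H_{j+1}(M_0,\Q)$, and $\delta=D_n+1$.

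It remains to see that $\o$ is trivial on $\Bun_{n,d}$. By Lemma \ref{l:bun} we may pull back along $L\mapsto L\oplus\O^{n-1}$, with $L\in\Bun_{1,d}$. Up to a constant line, $\det R\Gamma(\sEnd E)$ then becomes $\big(\det R\Gamma(L)\otimes\det R\Gamma(L^{-1})\big)^{n-1}$. This is a square.
\end{proof}

\section{The Case $n=3$}\label{s:three}

Here we deduce Corollary \ref{c:three} from the definition \eqref{e:Hn}. The hook functions of size at most $3$ are
\begin{align*}
\H_1&=\frac{(w-z)^g}{w-w^{-1}}, &
\H_2&=\H_1\frac{(w-z^3)^g}{w-z^4w}, &
\H_{11}&=\H_1\frac{(w^3-z)^g}{w^3-w^{-1}},\\
\H_3&=\H_2\frac{(w-z^5)^g}{w-z^4w^{-1}}, &
\H_{21}&=\H_1^2\frac{(w^3-z^3)^g}{w^3-z^4w}, &
\H_{111}&=\H_{11}\frac{(w^5-z)^g}{w^5-w^{-1}},
\end{align*}
and
\[
[y^3]\Log\Omega=\big(\H_3+\H_{21}-\H_2\H_1\big)+\big(\H_{111}-\H_{11}\H_1+\tfrac13\H_1^3-\tfrac13\psi_3\H_1\big).
\]
Multiply by $w-w^{-1}$ and let $w\to1$. By one application of l'H\^opital's rule, the first bracket tends to
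\[
(1-z)^g\left(\frac{(1-z^3)^g\big((1-z^5)^g-(1-z)^g\big)}{(1-z^4)^2}+\frac{g(1-z)^g(1-z^3)^{g-1}}{1-z^4}\right).
\]
In the second bracket put $w=e^s$. The terms in $s^{-2}$ and $s^{-1}$ cancel, and the limit is
\[
\frac{g(3g-1)}6(1-z)^{3g-2}-\frac g3(1-z)^{3g-1}+\frac{(1-z)^{3g}-(1-z^3)^g}9 .
\]
Setting $z=-t$ gives the corollary. Three consequences serve as checks.

\begin{enumerate}
\item For $r=2$ the Poincar\'e polynomial is $1+t$, as it must be for $\M_3\cong\C^\times$.
\item For $r=3$ it is $(1+t)^2(1+2t^3+2t^4+2t^5+t^6+4t^7+3t^8)$. Through degree $6$ this agrees with $\beta_3$.
\item For $r\ge3$ the expression in Corollary \ref{c:three} takes the value $-3^{r-3}$ at $t=-1$. For even $r$ this is the Euler characteristic of the twisted $\mathrm{PGl}_3$-character variety of genus $r/2$ \cite{HRV}, as the $E$-polynomial of \cite{LRV} requires.
\end{enumerate}

\section{Poincar\'e polynomial of $\M_n$}\label{s:poly}

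The computation of $h(\Nil^{ss}_{n,d})$ has four steps.
\begin{enumerate}
\item Recover it from an open substack $\U$ defined by a bound on $\ker\f$.
\item Cut $\U$ into smooth strata of known cohomology.
\item Add up the strata to get a sum over partitions.
\item Compare this sum with $\Omega$.
\end{enumerate}

Let $\Nil$ be the disjoint union of the $\Nil_{k,d}$ with $0\le k\le n$. All series in this section are taken modulo $y^{n+1}$. If $\V\subset\Nil$ is open and each $\V_{k,d}$ is of finite type, we put
\[
\Phi(\V):=\sum_{k,d}h(\V_{k,d})\,y^kT^{-d}.
\]
In every case below, $d$ is bounded above, so the coefficient of $y^k$ is a Laurent series in $T$.

\subsection{First Reduction: From semistability to a bound on the kernel}

The following proposition is proved in Section \ref{s:split}.

\begin{prop}\label{p:split}
Let $\A'\subset\Nil_{k',d'}$ and $\A''\subset\Nil_{k'',d''}$ be open and of finite type. Assume that there are no nonzero maps of Higgs bundles $E'\to E''$ with $E'\in\A'(\C)$ and $E''\in\A''(\C)$. Let $\S$ be the stack of extensions
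\[
0\to E'\to E\to E''\to0,\qquad E'\in\A',\ E''\in\A''.
\]
Assume that $\S$ is a closed substack of a locally closed $\W\subset\Nil_{k'+k'',d'+d''}$ of finite type. Then $H^{[*]}(\S)\to H^{[*]}(\W)$ is injective, and
\[
h(\W)=h(\A')\,h(\A'')+h(\W\setminus\S).
\]
\end{prop}

For $\mu\in\Q$, let $E_{>\mu}$ be the member of the Harder--Narasimhan filtration of $(E,\f)$ made of the pieces of slope greater than $\mu$. Let $\V^{>\mu}\subset\V$ be the open locus where $E_{>\mu}=E$. Let $\Nil^{\le\mu}$ be the open locus where $E_{>\mu}=0$.

A nilpotent Higgs bundle is an iterated extension of subsheaves of the bundles $\ker\f\otimes K^i$. So an upper bound on the slopes of the subsheaves of $\ker\f$ defines a bounded family in each $\Nil_{k,d}$. In particular $\Nil_{k,d}^{\le\mu}$ is of finite type.

\begin{cor}\label{c:cut}
Suppose that $E$ lies in $\V$ if and only if $E_{>\mu}$ does. Then
\[
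\Phi(\V)=\Phi(\V^{>\mu})\,\Phi(\Nil^{\le\mu}).
\]
\end{cor}

\begin{proof}
Divide $\V_{k,d}$ into parts according to the rank and degree of $E_{>\mu}$. The subsheaf $E_{>\mu}$ is the smallest $\f$-stable subsheaf $F$ that maximizes $d(F)-\mu\rk F$. This maximum is upper semicontinuous. Where it is constant, $\rk E_{>\mu}$ is lower semicontinuous. So the parts can be ordered in such a way that each initial union is open.

Each part is the image of the stack $\S$ of extensions with $\A'=\V^{>\mu}_{k',d'}$ and $\A''=\Nil^{\le\mu}_{k'',d''}$. The map from $\S$ to the part is proper, by properness of Quot schemes, and it is injective. It is unramified because there are no maps $E'\to E''$. So it is a closed immersion. Now apply Proposition \ref{p:split} to the parts one at a time.
\end{proof}

\begin{defn}
Fix an integer $A\ge1$ and put $c(m):=-Am^2$. Let $\U\subset\Nil$ be the locus where every subsheaf $F$ of $(\ker\f)_\C$ satisfies $d(F)\le c(\rk F)$.
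\end{defn}

This locus is open, by properness of Quot schemes, and each $\U_{k,d}$ is of finite type.

\begin{prop}\label{p:first}
If $d$ is prime to $n$ and sufficiently negative, then
\[
h(\Nil^{ss}_{n,d})=[y^nT^{-d}]\log\Phi(\U).
\]
\end{prop}

\begin{proof}
Put $\mu_0=-2An$ and $E'=E_{>\mu_0}$. If $E\in\U$, then clearly $E'\in\U$. Conversely, let $E'\in\U$, and let $F\subset(\ker\f)_\C$ have rank $m$. Let $m'$ be the rank of $F\cap E'$. The quotient $F/(F\cap E')$ is a $\f$-stable subsheaf of $E/E'$. Hence
\[
d(F)\le c(m')+(m-m')\mu_0\le c(m),
\]
and $E\in\U$. So Corollary \ref{c:cut} applies to $\U$ and $\mu_0$. Applying it also to the stacks $\Nil^{\le\mu}$, one slope at a time, we get
\[
\Phi(\U)=\Phi(\U^{>\mu_0})\prod_{\mu\le\mu_0}\Big(1+\sum_{e/k=\mu}h(\Nil^{ss}_{k,e})\,y^kT^{-e}\Big).
\]
The first factor involves only finitely many powers of $T$, and so does its logarithm. Since $d$ is prime to $n$, the coefficient of $y^nT^{-d}$ in the logarithm of the product is $h(\Nil^{ss}_{n,d})$.
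\end{proof}

\subsection{Second Reduction: From the bound to the strata}\label{s:second}

We attach the following sheaves to a nilpotent Higgs bundle $(E,\f)$. Put
\[
E_i:=\ker\f^i,\qquad G_i:=(E_i/E_{i-1})\otimes K^{1-i}.
\]
The field $\f$ induces injections $\ker\f=G_1\supset G_2\supset\cdots$. The ranks $\l_i=\rk G_i$ form a partition $\l$. Let $V_s$ be the saturation of $G_s$ in $G_1$, and put
\[
B_{s,i}:=(G_i\cap V_s)/(G_i\cap V_{s+1})\qquad(1\le i\le s).
\]
These are bundles of rank $m_s$, with $V_s/V_{s+1}=B_{s,1}\supset B_{s,2}\supset\dots\supset B_{s,s}$. Let $v_s=d(V_s)$. For $i<s$, let $e_{s,i}$ be the length of the torsion sheaf $R_{s,i}:=B_{s,i}/B_{s,i+1}$. Adding degrees gives
\begin{equation}\label{e:deg}
d(E)=(g-1)\nu(\l)+\sum_sv_s-\sum_{i<s}(s-i)\,e_{s,i}.
\end{equation}

A \emph{stratum} $\Sigma$ is a locus on which $\l$, the $v_s$ and the $e_{s,i}$ are fixed. Consider in turn the ranks of the $E_i$, the degrees of the $E_i$, the $v_s$, and the degrees of the $G_i\cap V_s$. Each is upper semicontinuous where the earlier ones are constant, being the largest rank or degree of a subsheaf subject to closed conditions. So the strata are locally closed. The finitely many strata that meet $\U_{k,d}$ can be ordered so that initial unions are open in $\U_{k,d}$.

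By properness of Quot schemes, $\Sigma$ is homeomorphic to the stack of Higgs bundles equipped with subsheaves of the prescribed ranks and degrees. We give $\Sigma$ that structure. Let $\Bun_{\l,v}$ be the stack of flagged bundles $V_1\supset V_2\supset\cdots$ with ranks $\l_s$ and $d(V_s)=v_s$. The next proposition is proved in Section \ref{s:strata}.

\begin{prop}\label{p:strata}
Each stratum $\Sigma$ is smooth, and so is the map $\Sigma\to\Bun_{\l,v}$. The space $H^{[*]}(\Sigma)$ is $\iota$-pure, and
\begin{equation}\label{e:stratum}
h(\Sigma)=\prod_s\Big(\beta_{m_s}\prod_{i<s}\,[x^{e_{s,i}}]\prod_{j=0}^{m_s-1}Z_{\l_i-\l_s+j}(x)\Big).
\end{equation}
\end{prop}

Call a stratum \emph{allowed} if $v_s\le c(\l_s)$ for all $s$. By \eqref{e:deg}, each $\Nil_{k,d}$ contains only finitely many allowed strata.

\begin{cor}\label{c:second}
$h(\U_{k,d})\equiv\sum h(\Sigma)\pmod{t^A}$, where the sum is over the allowed strata in $\Nil_{k,d}$.
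\end{cor}

\begin{proof}
A stratum that is not allowed does not meet $\U$. If $\Sigma$ is allowed, then $\Sigma\setminus\U$ has codimension at least $4A$ in $\Sigma$. This follows from Lemma \ref{l:codim} and the smoothness of $\Sigma\to\Bun_{\l,v}$. By facts (b) and (d), $H^{[i]}(\Sigma\cap\U)=H^{[i]}(\Sigma)$ for $i\le A$.

Now build $\U_{k,d}$ by adding the strata in order. By induction, every partial union is $\iota$-pure in degrees at most $A$. A connecting map $H^{[i]}\to H^{[i+1]}$ with $i<A$ commutes with $\iota$, which acts with opposite signs on its source and target. So it vanishes.
\end{proof}

\subsection{Third Reduction: From strata to partitions}

\begin{prop}\label{p:third}
$\Phi(\U)\equiv\Omega_A\pmod{t^A}$, where
\[
\Omega_A:=\sum_\l y^{|\l|}\,T^{-(g-1)\nu(\l)}\prod_m\frac{T^{-c(m)\ell_m}}{(T;T)_{\ell_m}}\cdot
\frac{\prod_{\square}(1+t^{2a+1}T^l)^g}{\prod_{a>0}(1-t^{4\lceil a/2\rceil}T^l)} .
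\]
\end{prop}

\begin{proof}
Fix $\l$, and sum $h(\Sigma)T^{-d}$ over the allowed strata using \eqref{e:deg} and \eqref{e:stratum}.

The subbundle $V_s$ depends only on its rank. So each part $m$ of $\l$ gives one integer $v\le c(m)$, which occurs $\ell_m$ times in $\sum v_s$. Summing over it gives $T^{-c(m)\ell_m}/(1-T^{\ell_m})$.

Summing over $e_{s,i}$ gives $\prod_{j<m_s}Z_{\l_i-\l_s+j}(T^{s-i})$. This is the product of the $Z_a(T^l)$ over the boxes in row $i$ and in the columns of height $s$. As $i<s$ vary, we obtain every box with $l>0$.

The bottom boxes of the columns of height $s$ have arms $0,\dots,m_s-1$, and they account for $\beta_{m_s}$.

Finally, the last boxes of the rows of length $m$ have arm $0$ and legs $0,\dots,\ell_m-1$. Those with $l>0$ have denominators $1-T^l$. Together with $1-T^{\ell_m}$ these make up $(T;T)_{\ell_m}$.
\end{proof}

\subsection{Wrapping up}

Both $\Omega_A$ and $\Omega$ are specializations of one series. Take variables $y_1,\dots,y_n$, $p_0,\dots,p_{n-1}$ and $u_1,\dots,u_{n-1}$, put $u_0=0$, and define
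\begin{equation}\label{e:Psi}
\Psi:=\sum_{\l:\,\l_1\le n}(-1)^{(g-1)|\l|}\,T^{-(g-1)\nu(\l)}\prod_m\frac{y_m^{\ell_m}}{(T;T)_{\ell_m}}\prod_{\square}\frac{(1-p_aT^l)^g}{1-u_aT^l}.
\end{equation}
By Lemma \ref{l:pole}, $\Psi$ is admissible. Consider two substitutions:
\begin{align*}
\text{(I)}\quad&y_m=y^mT^{-c(m)},\quad p_a=z^{2a+1},\quad u_a=z^{4\lceil a/2\rceil};\\[3pt]
\text{(II)}\quad&T=w^{-2},\quad y_m=(w^{g-1}y)^m,\quad p_a=z^{2a+1}w^{-1},\quad
u_a=\begin{cases}z^{2a+2}&a\text{ odd},\\ z^{2a}w^{-2}&a\text{ even}.\end{cases}
\end{align*}
Here the formulas for $u_a$ apply to $a>0$. After replacing $y$ by $(-1)^{g-1}y$, substitution (I) turns $\Psi$ into $\Omega_A$ with $t=-z$, and (II) turns $\Psi$ into $\Omega$. To see the second claim, pull $w^{2l+1}$ out of each factor of \eqref{e:hook}.

\begin{prop}\label{p:wrap}
For odd $k\le n$, the series $F_k(z,T):=(1-T)[y^k]\Log\Omega_A$ lies in $\Z[T^{\pm1}][[z]]$. The function $\HH_k$ lies in $\Z[w^{\pm1}][[z]]$, and $F_k(z,1)=\HH_k(z,1)$.
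\end{prop}

\begin{proof}
Monomial substitutions commute with $\Log$. For odd $k$, the coefficient $[y^k]\Log$ involves only the $\psi_j$ with $j$ odd. So replacing $y$ by $-y$ just changes its sign.

Give $y_m$ degree $m$, and let $f_k$ be the part of degree $k$ of $(-1)^{g-1}(1-T)\Log\Psi$. It is a polynomial in the $y_m$ and a power series in the $p_a$ and $u_a$, with coefficients in $\Z[T^{\pm1}]$. At $y=1$, substitution (I) sends $f_k$ to $F_k$, and (II) sends $wf_k$ to $\HH_k$. The two substitutions agree when $T=w=1$.
\end{proof}

\subsection{Proof of Main Statement}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Proposition \ref{p:wrap}, $\HH_n$ has no pole along $w=1$. Fix $A$. Since $n$ is odd,
\[
[y^n]\log\Omega_A=\sum_{j\mid n}\frac1j\,\frac{F_{n/j}(z^j,T^j)}{1-T^j}.
\]
If $d$ is prime to $n$, only $j=1$ contributes to the coefficient of $T^{-d}$. Modulo $z^A$, the series $F_n$ is a Laurent polynomial in $T$. So for $d$ sufficiently negative this coefficient is $F_n(z,1)$ modulo $z^A$.

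Propositions \ref{p:first}, \ref{p:third} and \ref{p:wrap} now give
\[
h(\Nil^{ss}_{n,d})\equiv\HH_n(-t,1)\pmod{t^A}.
\]
The left side depends only on $d$ modulo $n$, so this holds for every $d$ prime to $n$. As $A$ is arbitrary, the two sides are equal. Proposition \ref{p:nah} finishes the proof.
\end{proof}

\section{The Workshop}\label{s:work}

\subsection{The Splitting}\label{s:split}

We prove Proposition \ref{p:split}. The local picture is a quadric $\{x\cdot x'=0\}\subset\R^\kappa\times\R^\kappa$, with $\S$ the subspace $\{x'=0\}$. The subspace $\{x=x'\}$ is transverse to $\S$, and it meets the quadric only at the origin. So its Thom class detects $\S$ in the homology of the quadric. This has no counterpart over $\C$.

The function that plays the role of $x\cdot x'$ below is the potential of dimensional reduction \cite{KS}, evaluated at an idempotent. Its use was suggested by Davison's support lemma \cite{Dav}.

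\subsubsection*{First step: The homology of $\S$}

Let $\mathcal C$ be the complex $\sHom(E'',E')\to\sHom(E'',E')\otimes K$ given by the Higgs fields. By Serre duality, $\HH^2(\mathcal C)$ is dual to the space of maps of Higgs bundles $E'\to E''$, which is zero. So $\pi\colon\S\to\A'\times\A''$ is the vector bundle stack $R\Gamma(\mathcal C)[1]$.

Put $k=k'+k''$. The rank of $\pi$ is $2k'k''(g-1)=D_k-D_{k'}-D_{k''}$. By Serre duality again, $\ori_\pi$ is the orientation system of $\det R\Gamma\big(\sHom(E'',E')\oplus\sHom(E',E'')\big)$. Hence $\o|_\S=\pi^*(\o\boxtimes\o)\otimes\ori_\pi$, and $\pi^*$ is an isomorphism
\[
H^{[*]}(\A')\otimes H^{[*]}(\A'')\to H^{[*]}(\S).
\]
By fact (a), it only remains to prove injectivity.

\subsubsection*{Second step: A Morse--Bott function}

Choose an open substack of finite type of $\Bun_{k,d'+d''}$ that contains the underlying bundles of $\W$. Choose a reduced divisor $\Delta$ on $X$ so large that $\Hom(E,F(-\Delta))=0$ for all $E,F$ in this substack. Call a trivialization over $\Delta$ a \emph{framing}.

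These bundles, with framings, form a smooth algebraic space, since they have no automorphisms. The space is separated. Indeed, an isomorphism between the generic fibres of two families can be rescaled to have a nonzero limit. If any rescaling were needed, the limit would vanish on $\Delta$. So the limit respects the framings, and it is an isomorphism for reasons of degree.

Let $\mathcal T$ be the real locus of the cotangent bundle of this space. It is a symplectic manifold, and its points are framed bundles with a field $\f\colon E\to E\otimes K(\Delta)$. The group $\Gamma=\prod_{x\in\Delta}\Gl_k(\C)$ acts on $\mathcal T$ by changing the framing, and its moment map is the residue of $\f$.

Let $S\subset Y\subset\mathcal T$ be the preimages of $\S\subset\W$. Then the real loci of $\S$ and $\W$ are $[S/\Gamma]$ and $[Y/\Gamma]$.

Let $\rho\colon\R^\times\to\Gamma$ send $s$ to $\operatorname{diag}(sI_{k'},I_{k''})$ at every point of $\Delta$. Let $L$ be its centralizer, with maximal compact subgroup $L_c$. Let $W\colon\mathcal T\to\R$ be the component of the moment map along $\rho$. It is $L$-invariant. It vanishes on $Y$, where $\f$ has no poles.

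The critical set of $W$ is the fixed locus $\mathcal F$ of $\rho$. This is a submanifold, and it consists of the direct sums of two framed objects of ranks $k'$ and $k''$. Let $B\subset\mathcal F$ be the set of such sums with $(E',E'')\in\A'\times\A''$. Then $B\subset S$, and $[B/L]$ is the real locus of $\A'\times\A''$. Since $\A'$ and $\A''$ are open, $B$ is open in $Y\cap\mathcal F$. Replace $\mathcal F$ by an $L$-stable open subset so that $Y\cap\mathcal F=B$.

In the space of framed bundles, the normal space to the fixed locus is
\[
H^1\big(\sHom(E',E'')(-\Delta)\big)\oplus H^1\big(\sHom(E'',E')(-\Delta)\big).
\]
It has weights $\pm1$ under $\rho$, and its dimension is
\[
\kappa:=2k'k''(g-1+\deg\Delta).
\]
So the normal bundle of $\mathcal F$ in $\mathcal T$ is the sum of two weight spaces of rank $\kappa$, in symplectic duality. The Hessian of $W$ is $(u,u')\mapsto\omega(\dot\rho u,u')$, with $\omega$ the symplectic form. It is therefore nondegenerate on the normal bundle, of signature $(\kappa,\kappa)$.

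\subsubsection*{Third step: The Thom class}

Split the normal bundle $L_c$-equivariantly as $\mathcal N^+\oplus\mathcal N^-$, with the Hessian positive definite on $\mathcal N^+$ and negative definite on $\mathcal N^-$. Take an $L_c$-invariant tubular neighbourhood $U$ of $\mathcal F$. Let $\sigma$ be the tautological section of the pullback of $\mathcal N^-$ to $U$, and let $\Pi=\sigma^{-1}(0)$.

The function $W$ vanishes on $\mathcal F$, since it is linear on the cotangent fibres and $\rho$ fixes the base points. After shrinking $U$, we have $W>0$ on $\Pi\setminus\mathcal F$. As $W$ vanishes on $Y$, it follows that
\[
Y\cap\Pi=S\cap\Pi=B .
\]
Let $\tau\in H^\kappa_{L_c}(U,U\setminus\Pi;\ori_{\mathcal N^-})$ be the pullback by $\sigma$ of the Thom class. We define a map
\[
\Theta\colon H_*(\W,\o)\to H_*([B/L_c],\o\otimes\ori_{\mathcal N^-})
\]
as follows. Pull back along the smooth oriented map $[Y/L_c]\to[Y/\Gamma]$, restrict to $Y\cap U$, and take the cap product with $\tau$. The same recipe defines a map $\Theta_\S$ on $H_*(\S,\o)$. Since $\S$ is closed in $\W$, the map $\Theta_\S$ factors through $\Theta$. So it suffices to show that $\Theta_\S$ is injective.

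\subsubsection*{Fourth step: Transversality}

Let $S^\circ\subset S$ be the open neighbourhood of $B$ where $E'|_\Delta$ projects isomorphically to the first $k'$ coordinates of the framing. On $S^\circ$, both $E'$ and $E''$ inherit framings. This defines an $L$-equivariant smooth retraction $\tilde\pi\colon S^\circ\to B$ that lifts $\pi$. Its relative dimension is
\[
2k'k''(g-1)+\dim\Gamma/L=\kappa .
\]

Let $b\in B$, and let $\Lambda\subset T_b\mathcal T$ be the tangent space to the fibre $\tilde\pi^{-1}(b)$. It is built from $\HH^*(\mathcal C)$ and the tangent space of $\Gamma/L$, so $\rho$ has only the weights $\pm1$ on it. Hence $\Lambda\cap T_b\mathcal F=0$. The function $W$ vanishes on the fibre, and $b$ is a critical point, so the Hessian vanishes on $\Lambda$. On $T_b\Pi=T_b\mathcal F\oplus\mathcal N_b^+$ the Hessian is positive away from $T_b\mathcal F$. Therefore $\Lambda\cap T_b\Pi=0$.

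By dimensions, $d\sigma$ maps $\Lambda$ isomorphically onto $\mathcal N^-_b$. So $\tau$ restricts to a Thom class for the section $B$ of $\tilde\pi$. This identifies $\ori_{\mathcal N^-}$ with $\ori_{\tilde\pi}$ along $B$, and cap product with $\tau$ is then a left inverse of $\tilde\pi^*$.

Consequently $\Theta_\S\circ\pi^*$ is the pullback along $[B/L_c]\to[B/L]$. This is an isomorphism, because $L/L_c$ is contractible. Since $\pi^*$ is an isomorphism, so is $\Theta_\S$. This proves Proposition \ref{p:split}.\qed

\subsection{The Strata}\label{s:strata}

We prove Proposition \ref{p:strata}, with the notation of Section \ref{s:second}. We begin with Quot schemes.

\begin{lem}\label{l:quot}
Let $\ZZ$ be a smooth stack with connected real locus, and let $B$ be a family of bundles of rank $m$ on $X$ over $\ZZ$. Let $Q\to\ZZ$ parametrize the subsheaves $B'\subset B$ with $B/B'$ torsion of length $e$. Assume that $\iota$ acts on $\ZZ$, $B$ and a local system $\L$, and that $H^*(\ZZ,\L)$ is $\iota$-pure. Then $H^*(Q,\L\otimes\e^a)$ is $\iota$-pure, and
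\[
t^{2ae}P(Q,\L\otimes\e^a)=P(\ZZ,\L)\cdot[x^e]\prod_{j=0}^{m-1}Z_{a+j}(x).
\]
\end{lem}

\begin{proof}
Let $\tilde Q$ parametrize the chains $B=B^0\supset B^1\supset\dots\supset B^e$ with quotients of length one. Each step consists of a point of $N$ and a complex hyperplane in the fibre of the previous bundle at that point. The first Chern class of the quotient line takes values in $\ori$. By the Leray--Hirsch theorem,
\[
H^*(\tilde Q,\L\otimes\e^a)\cong H^*(\ZZ,\L)\otimes\Big(\bigoplus_{j<m}H^*(N,\ori^{a+j})[-2j]\Big)^{\otimes e}.
\]
This space is $\iota$-pure. We also see that $H^*(\tilde Q,\e^a)$ surjects onto the cohomology of each fibre of $\tilde Q\to\ZZ$.

The map $f\colon\tilde Q\to Q$ is proper. It is a covering of degree $e!$ over the dense open set where the support of $B/B'$ is reduced. By Remark \ref{r:orient}, both spaces have orientation system $\e^m$ relative to $\ZZ$, compatibly with this covering. So $f_*f^*=e!$, and $f_*$ commutes with restriction to the fibres over $\ZZ$. Hence $H^*(Q,\L\otimes\e^a)$ is $\iota$-pure, and $H^*(Q,\e^a)$ surjects onto the cohomology of each fibre $Q_0$. By Leray--Hirsch,
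\[
P(Q,\L\otimes\e^a)=P(\ZZ,\L)\,P(Q_0,\e^a).
\]

The real locus of $\Bun_{m,d}$ is connected. So to compute $P(Q_0,\e^a)$ we may take $B=L_0\oplus\dots\oplus L_{m-1}$, with each $L_j$ pulled back from the $\xi$-line. Filter $B$ by the partial sums. A subsheaf $B'$ has graded pieces $L'_j\subset L_j$, of colengths $e_j$.

The locus where the $e_j$ are fixed is a vector bundle over $\prod_j\Sym^{e_j}N$. Its normal bundle has graded pieces $\Hom(L_i',L_j/L'_j)$ with $i<j$. So it has rank $2\sum_jje_j$, and its orientation system is $\e^j$ on the $j$th factor. All terms in the Gysin sequences are $\iota$-pure, so the sequences split. Formula \eqref{e:Z} now gives the result.
\end{proof}

Fix a stratum $\Sigma$. Let $\mathcal K\supset\Sigma$ be the stack of nilpotent Higgs bundles for which the $E_i$ have the same ranks and degrees as on $\Sigma$. Let $\mathcal G$ be the stack of chains of injections $G_1\supset G_2\supset\cdots$ of the corresponding ranks and degrees.

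\subsubsection*{First step: The orientation of $\mathcal K$}

Let $\p\subset\sEnd E$ be the parabolic subalgebra of the flag $E_\bullet$, and let $\n$ be its nilradical. The stack $\mathcal K$ is open in the stack of flagged bundles with a section $\f$ of $\n\otimes K$. Its deformation complex is $[\,\cdot\,,\f]\colon\p\to\n\otimes K$.

At the generic point of $X$, the centralizer of $\f$ lies in $\p$ and has dimension $\sum\l_i^2=\rk\p-\rk\n$. So the differential is generically surjective, and $\mathcal K$ is smooth.

Serre duality identifies $R\Gamma(\n\otimes K)$ with the dual of $R\Gamma(\sEnd E/\p)[1]$. It follows that $\dim\mathcal K=D_k$ and $\ori_{\mathcal K}\cong\o$. This isomorphism is natural in $(X,E,\f)$, so it commutes with $\iota$.

\subsubsection*{Second step: The fibrations}

The map $\mathcal K\to\mathcal G$ is an affine fibration (compare \cite{MS}). To see this, regard $(E,\f)$ as an extension of $(E'',\f'')=E/E_1$ by $(E_1,0)$, and use induction on the number of rows of $\l$. We must prescribe the injection $\ker\f''\to E_1\otimes K$. The extensions that induce a given one form a torsor under $R\Gamma[1]$ of the complex
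\[
\sHom(E'',E_1)\to\sHom(E''/\ker\f'',E_1\otimes K).
\]
Its differential is composition with $\f''$. This is generically surjective, because $\f''$ is injective on $E''/\ker\f''$.

The stratum $\Sigma$ is the preimage of the locus $\bar\Sigma\subset\mathcal G$ where the $v_s$ and $e_{s,i}$ are fixed. Let $\mathcal Q_s$ be the stack of chains $B_{s,1}\supset\dots\supset B_{s,s}$. It is a tower of Quot schemes over a stack of bundles of rank $m_s$.

A point of $\bar\Sigma$ determines a flag $V_\bullet$ and, for each $s$, a point of $\mathcal Q_s$ over $V_s/V_{s+1}$. Conversely, given these data, we construct $G_{i+1}\subset G_i$ by choosing $G_{i+1}\cap V_s$ for $s$ decreasing to $i+1$. Each choice lies in an affine space over
\[
\Hom\big(B_{s,i+1},\ (G_i\cap V_{s+1})/(G_{i+1}\cap V_{s+1})\big).
\]
There is no obstruction, because the second sheaf is torsion. The map from $\Bun_{\l,v}$ to the graded pieces is also an affine fibration. We conclude that $\Sigma\to\Bun_{\l,v}$ is smooth, and that $\Sigma\to\prod_s\mathcal Q_s$ is an affine fibration.

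\subsubsection*{Third step: The normal bundle}

The deformation complex of a chain $G_\bullet$ is $\bigoplus_i\sEnd G_i\to\bigoplus_i\sHom(G_{i+1},G_i)$. The deformations inside $\bar\Sigma$ are governed by the subcomplex that preserves the filtration by the $G_i\cap V_s$. The quotient complex has one graded piece for each pair $s'<s$, namely
\[
\bigoplus_{i\le s'}\sHom(B_{s,i},B_{s',i})\longrightarrow\bigoplus_{i\le s'}\sHom(B_{s,i+1},B_{s',i}).
\]
This differential is triangular, and its diagonal entries are the restrictions to $B_{s,i+1}\subset B_{s,i}$. So it is injective with torsion cokernel.

Hence $\Sigma$ is a smooth substack of $\mathcal K$. Its normal bundle has graded pieces $\Ext^1(R_{s,i},B_{s',i})$ for $i\le s'<s$. For fixed $(s,i)$, the ranks $m_{s'}$ add up to $\l_i-\l_s$. By Remark \ref{r:orient}, the normal bundle has rank and orientation system
\[
\gamma=2\sum_{i<s}(\l_i-\l_s)\,e_{s,i},\qquad\L=\bigotimes_{i<s}\e_{s,i}^{\,\l_i-\l_s},
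\]
where $\e_{s,i}$ is pulled back by the support of $R_{s,i}$.

\subsubsection*{Fourth step: The values}

By fact (b) and the three steps above, there are isomorphisms compatible with $\iota$
\[
H^{[j]}(\Sigma)=H^{j-\gamma}(\Sigma,\L)=H^{j-\gamma}\Big(\prod_s\mathcal Q_s,\L\Big).
\]
Apply Lemma \ref{l:bun} at the bottom of each tower $\mathcal Q_s$, and Lemma \ref{l:quot} with $a=\l_i-\l_s$ at its $i$th step. As $\gamma$ is even, $H^{[*]}(\Sigma)$ is $\iota$-pure, and its Poincar\'e series is \eqref{e:stratum}. This proves Proposition \ref{p:strata}.\qed

\appendix
\section{Two Lemmas}

\begin{lem}\label{l:codim}
Suppose that $v_s\le c(\l_s)$ for all $s$. Consider the locus in $\Bun_{\l,v}$ where $V=V_1$ has, over $\C$, a subsheaf $F$ with $d(F)>c(\rk F)$. It has codimension at least $4A$.
\end{lem}

\begin{proof}
We work over $\C$, at a point of this locus. Since $c$ is concave, some member of the Harder--Narasimhan filtration of $V$ has $d-c(\rk)>0$. Let $F$ be a member that maximizes this quantity, and let $m$ be its rank. By hypothesis, $F$ is neither $0$ nor a member of the flag $V_\bullet$.

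Compare $F$ with its two neighbours in the filtration. By maximality, the Harder--Narasimhan slopes of $F$ are at least $-A(2m-1)$, and those of $V/F$ are at most $-A(2m+1)$. Our slopes are half the usual ones. So every nonzero subsheaf of $\sHom(F,V/F)$ has degree at most $-4A$.

Let $\p\subset\sEnd V$ preserve the flag, and let $I$ be the saturation of the image of $\p\to\sHom(F,V/F)$. It is nonzero, because $F$ is not in the flag. By Riemann--Roch and $g\ge1$, we have $h^1(I)\ge4A$. The map $H^1(\p)\to H^1(I)$ is onto, since $\p\to I$ has torsion cokernel.

Take a smooth chart of $\Bun_{\l,v}$ and a general point of a reduced component of the locus. It suffices to show that each tangent vector to the component has a class $\alpha\in H^1(\p)$ that dies in $H^1(I)$.

Near a general point, the subbundle $F$ varies in a family. Over a dense affine open set $U\subset C$, its position relative to the flag is constant in this family. So the first order deformation has a trivialization over $U$ that preserves both the flag and $F$.

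Cover $C$ by $U$ and a second affine open set $U'$. Over $U'$, choose one trivialization that preserves the flag and another that preserves $F$. The first gives a cocycle in $\p(U\cap U')$ representing $\alpha$. The second shows that the image of this cocycle in $\sHom(F,V/F)$ extends to $U'$. The extension lies generically in $I$, hence it lies in $I$. So the image of $\alpha$ in $H^1(I)$ is zero.
\end{proof}

A regularity statement like the next one is the main point of \cite{Mel}. We derive ours from Theorem \ref{t:KS}.

\begin{lem}\label{l:pole}
The series $\Psi$ of \eqref{e:Psi} is admissible in the variables $y_m$, $p_a$ and $u_a$.
\end{lem}

\begin{proof}
For $1\le j\le m\le n$ put $L_{j,m}=\ell_j+\dots+\ell_m$, and put $L_{j,j-1}=0$. The boxes in column $j$ and in the rows of length $m$ have arm $m-j$. Their legs run from $L_{j,m-1}$ to $L_{j,m}-1$. Therefore
\[
\prod_\square\frac{(1-p_aT^l)^g}{1-u_aT^l}=\prod_{j\le m}\Exp\Big[(u_{m-j}-g\,p_{m-j})\,\frac{T^{L_{j,m-1}}-T^{L_{j,m}}}{1-T}\Big].
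\]
The right side is a finite product of factors $\Exp\big[\pm x_\alpha T^{L_\alpha}/(1-T)\big]$. Here each $x_\alpha$ is one of the $p_a$ or $u_a$, and each $L_\alpha$ is an integral linear form in the $\ell_m$.

For the moment, treat the $x_\alpha$ as independent variables. The series
\[
\prod_m\Exp\Big[\frac{y_m}{1-T}\Big]\prod_\alpha\Exp\Big[\frac{\pm x_\alpha}{1-T}\Big]
\]
is admissible. Multiply its coefficient of $\prod y_m^{\ell_m}\prod x_\alpha^{k_\alpha}$ by
\[
(-1)^{(g-1)\sum m\ell_m}\;T^{\,\sum_\alpha k_\alpha L_\alpha-(g-1)\nu(\l)} .
\]
By \eqref{e:nu}, this is a twist of the form in Theorem \ref{t:KS}, so the result is admissible. Specializing each $x_\alpha$ to its value preserves admissibility and gives $\Psi$.
\end{proof}

\end{document}
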